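\documentclass[a4paper,final]{lipics-v2021}
\usepackage{amsmath,amssymb}
\nolinenumbers
\hideLIPIcs

\newtheorem{problem}{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\rem}{\operatorname{rem}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Parametrizability of word equations is decidable}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
A word equation is parametrizable if finitely many formulas with word parameters and integer exponents describe all of its solutions. Hmelevski\u{\i} proved in 1971 that constant-free equations in three variables are parametrizable and that some equations in four variables are not. We characterize the parametrizable equations in any number of variables, with or without constants. The only obstruction is an infinite family of most general solutions with bounded exponent of periodicity, and if it occurs, then it already arises from iterating a single morphism. We prove that parametrizability is decidable and that a parametrization can be computed whenever one exists. Along the way we show that word equations with the predicate $x\in y^*$ are decidable. It follows that length constraints, which are undecidable in general, are decidable for parametrizable equations.
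\end{abstract}

\section{Introduction}

The oldest way to write down infinitely many solutions of a word equation is a formula with exponents. Some equations can be solved completely in this way and others cannot. In this article we locate the dividing line, in terms of the exponent of periodicity, and we give an algorithm that finds out on which side a given equation lies.

\subsection{A Question}

The solutions of $abX=Xba$ are the words $(ab)^ia$. The solutions of $XaY=YaX$ are given by $X=(Za)^iZ$ and $Y=(Za)^jZ$, where $Z$ is any word. An equation is \emph{parametrizable} if a finite list of such formulas, possibly with nested exponents, yields exactly its solutions. The similar looking equation $XabY=YbaX$ has no such list. Among its solutions are arbitrarily long factors of the Fibonacci word~\cite{Weinbaum}, and these contain no high powers.

Diekert, Natterer, and Thumm~\cite{DNT1,DNT2} conjecture that an equation with infinitely many solutions has solutions containing arbitrarily high powers, and they prove this for quadratic equations. For parametrizable equations the conjecture is evident. They contrast this usual source of infinite solution sets with $XabY=YbaX$, where the high powers are hidden. This suggests a structural question.
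\begin{center}
\emph{Are solutions of Fibonacci type the only obstacle to a parametrization,\\ and can an algorithm tell whether a given equation is parametrizable?}
\end{center}

Two obvious criteria fail. Long solutions without high powers prove nothing, as $X=X$ shows. Cycles of Nielsen transformations prove nothing either: they run through the Euclidean algorithm for $XaY=YaX$ just as they do for $XabY=YbaX$.

\subsection{Historical Background}

Parametric words were introduced by Lyndon~\cite{Lyndon} for equations in free groups. Hmelevski\u{\i}~\cite{Hme} showed that all constant-free word equations in three variables are parametrizable, whereas $XYZ=ZWX$ is not. Czeizler~\cite{Czeizler} gave a short proof of the negative result. Karhum\"aki and Saarela~\cite{KS} reproved the positive one, and Saarela~\cite{Saarela} recently showed that three numerical parameters and two levels of nesting suffice for it.

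For arbitrary equations, research turned to richer descriptions. After Makanin's proof that satisfiability is decidable~\cite{Makanin}, Jaffar~\cite{Jaffar} showed how to enumerate the most general solutions. Plandowski~\cite{Plandowski} represented all solutions by a finite graph, from which he decided whether the solution set is finite and whether its exponent of periodicity is bounded. Recompression simplified and extended this description~\cite{Jez,DJP}, and Sela~\cite{Sela} gave a geometric one. We are not aware of an earlier criterion or decision procedure for parametrizability of arbitrary equations.

Explicit formulas are useful in the presence of length constraints. Gambhir~\cite{Gambhir} has shown that word equations with linear length constraints are undecidable. Decidable cases include regular-oriented equations~\cite{LM} and quadratic equations in two variables~\cite{DK}.

\subsection{Our Contribution}

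We allow solutions to use letters other than the constants. Call a solution \emph{tight} if it cannot be obtained from a shorter solution by substituting nonempty words for such letters. Up to identification of letters, these are the principal solutions of Lentin~\cite{Lentin}. The formal definition is in Section~\ref{sec:tight}. The alphabet of constants always has at least two letters.

\begin{theorem}\label{thm:char}
For every system $E$ of word equations the following are equivalent.
\begin{bracketenumerate}
\item $E$ is parametrizable.
\item For every $k$, the tight solutions of $E$ with exponent of periodicity at most $k$ have bounded length.
\item The tight solutions of $E$ have run-length grammars of bounded size.
\end{bracketenumerate}
If these conditions fail, then there are morphisms $\varphi,\psi$ and a word $u$ such that the words $\psi\varphi^t(u)$, $t\in\N$, are solution words of bounded exponent of periodicity, and the lengths of their underlying tight solutions tend to infinity.
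\end{theorem}

\begin{theorem}\label{thm:dec}
It is decidable whether a system of word equations is parametrizable. If it is, then a parametrization can be computed.
\end{theorem}

Checking that a proposed list of formulas misses no solution is a $\forall\exists$ problem. The main work is to remove the existential quantifier. We show that in the parametrizable case the parameters can be \emph{computed} from a solution by a bounded number of operations that commute with substitutions. The remaining universal statement is decided by the next result.

\begin{theorem}\label{thm:star}
The existential theory of a finitely generated free monoid with constants and the binary predicate $x\in y^*$ is decidable.
\end{theorem}

As an application, satisfiability with regular constraints and length constraints is decidable for all parametrizable equations (Corollary~\ref{cor:length}). We do not settle the conjecture of~\cite{DNT1} here, and our algorithm comes without a complexity bound.

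Several ingredients are adapted from earlier work. Following positions of a solution to the boundaries of variables is the method of~\cite{PR,KMP}. Section~\ref{sec:self} uses a variant of recompression~\cite{Jez}. Section~\ref{sec:star} extends Hmelevski\u{\i}'s linear systems for exponents~\cite{Hme,KP}. Merging periods by a greatest common divisor, as in Lemma~\ref{lem:marks}, is familiar from Makanin's algorithm and from~\cite{AHT}.

\section{Notation and Preliminaries}

The empty word is $1$. A word $w$ of length $N$ has \emph{gaps} $0,\dots,N$ and \emph{cells} $1,\dots,N$. Cell $i$ lies between the gaps $i-1$ and $i$ and carries the $i$-th letter. The factor between two gaps $i\le j$ is $w[i,j]$. The \emph{exponent of periodicity} $\exp(w)$ is the largest $e$ such that $p^e$ is a factor of $w$ for some $p\ne1$.

We use standard facts on primitive words~\cite{Lothaire}. A primitive word $p$ occurs in $p^\omega=ppp\cdots$ only at multiples of $|p|$. Two nonempty words commute if and only if they have the same primitive root. The theorem of Fine and Wilf has the following consequence.

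\begin{lemma}\label{lem:fw}
Let $p,q$ be primitive with $|q|\le|p|$. If $p^\omega$ and $q^\omega$ have a common factor of length $2|p|$, then $p$ and $q$ are conjugate.
\end{lemma}

A \emph{run-length grammar} for $w$ is a list of words containing $w$ in which each entry is a letter, a product of two earlier entries, or a power of an earlier entry. Its \emph{size} is the number of entries.

We rely on two decidability results. Satisfiability of systems of word equations is decidable~\cite{Makanin}. The existential theory of $(\N,0,1,+,\mid)$, where $\mid$ is divisibility, is decidable~\cite{Beltyukov,Lipshitz}.

\section{Word Equations}

Fix a finite alphabet $\Sigma$ of constants containing letters $a\neq b$. An \emph{equation} $E$ has the form $U=V$ with $U,V\in(\Sigma\cup\cX)^*$, where $\cX$ is a finite set of variables. A \emph{solution} over a finite alphabet $\Gamma\supseteq\Sigma$ is a morphism $\sigma:(\Sigma\cup\cX)^*\to\Gamma^*$ that fixes $\Sigma$ and satisfies $\sigma(U)=\sigma(V)$. The set of solutions over $\Sigma$ is $\Sol(E)$.

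The two equations $U_1=V_1$ and $U_2=V_2$ have the same solutions, over every alphabet, as
\[
U_1aU_2U_1bU_2=V_1aV_2V_1bV_2 .
\]
We therefore treat a system as a single equation. By adding equations $X=X$, we assume that every variable occurs in it. Put $n=|UV|\geq 1$.

The \emph{solution word} of $\sigma$ is $w_\sigma=\sigma(U)$. Length, exponent of periodicity, and grammars of $\sigma$ are those of $w_\sigma$. A \emph{substitution} is a nonerasing morphism between alphabets containing $\Sigma$ that fixes $\Sigma$. If $\tau$ is a solution and $\theta$ is a substitution, then $\theta\tau$ is a solution.

\subsection{Tight Solutions}\label{sec:tight}

Each occurrence of a symbol in $U$ or in $V$ occupies an interval of $w_\sigma$. The endpoints of these intervals are the \emph{cuts}. Two gaps, or two cells, are \emph{linked} if they have the same offset in two occurrences of one variable. They are \emph{connected} if a chain of links joins them. Connected cells carry the same letter.

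\begin{definition}
A gap is \emph{anchored} if it is connected to a cut. A solution is \emph{tight} if all its gaps are anchored.
\end{definition}

\begin{lemma}\label{lem:tight}
Let $\sigma$ and $\tau$ be solutions and let $\theta$ be a substitution.
\begin{bracketenumerate}
\item The solutions $\theta\tau$ and $\tau$ have equally many anchored gaps.
\item Every solution has the form $\theta\tau$ with $\tau$ tight.
\item In a tight solution every cell is connected to the first cell of a symbol occurrence. In particular, there are at most $n$ classes of connected cells.
\item If $\sigma=\theta\tau$ has at most $c$ classes of connected cells, then $|\sigma|\le c\,|\tau|$.
\end{bracketenumerate}
\end{lemma}
\begin{proof}
(1) The injection $i\mapsto|\theta(w_\tau[0,i])|$ maps the cuts onto the cuts. It maps the gaps linked to $i$ onto the gaps linked to the image of $i$.

(2) Split $w_\sigma$ at its anchored gaps. All occurrences of a variable are split alike, and each constant is a piece. Replace the pieces of length at least two by new letters, one for each distinct piece. This gives a solution $\tau$, which is tight by~(1).

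(3) Follow a chain of links from the left gap of the cell until it first meets a cut. Before that moment the gap is interior to the occurrence in use, so the cell travels with it.

(4) Split $w_\sigma$ into the images of the letters of $w_\tau$. Links preserve the offset within a piece, so the cells of one piece lie in distinct classes.
\end{proof}

By (1) and (2), a solution is tight if and only if it is not of the form $\theta\tau$ with $\tau$ shorter.

\begin{example}
The tight solutions of $X=X$ have length at most one. The tight solutions of $XaY=YaX$ include $(a^i,a^j)$ whenever $i+1$ and $j+1$ are coprime. An induction on length shows that no solution of $XabY=YbaX$ uses a third letter, so all its solutions are tight, including those from the Fibonacci word.
\end{example}

\subsection{Parametric Solutions}

\begin{definition}
\emph{Parametric words} are built from $1$, constants, and \emph{word parameters} by concatenation and by forming $u^e$, where $e$ is a \emph{numerical parameter}. Assign a parametric word to each variable, and fix a system of linear equations with integer coefficients in the numerical parameters. The \emph{values} of this assignment arise by choosing words in $\Sigma^*$ for the word parameters and natural numbers that satisfy the system. The assignment is a \emph{parametric solution} if all its values solve $E$. The equation $E$ is \emph{parametrizable} if $\Sol(E)$ is the set of values of finitely many parametric solutions.
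\end{definition}

The next proof does not use that the conditions on the exponents are linear. By Theorem~\ref{thm:char}, allowing arbitrary conditions therefore gives the same class of equations.

\begin{proposition}\label{prop:easy}
If $E$ is parametrizable, then for every $k$ its tight solutions with exponent of periodicity at most $k$ have bounded length.
\end{proposition}
\begin{proof}
Let $\tau$ be such a solution. By Lemma~\ref{lem:tight}(3) we may assume that its letters lie in $\Sigma\cup\{z_1,\dots,z_n\}$. Define a substitution by $\theta(z_i)=ba^{k+i}b$ and put $r=k+n+2$. If $w$ has no factor $a^{k+1}$, then every occurrence of $ba^{k+i}b$ in $\theta(w)$ is the image of a letter. So $\theta$ is injective on such words. Moreover, the $r$ letters on either side of a gap of $\theta(w)$ determine whether the gap is a boundary between images of letters.

Suppose that $\theta(w_\tau)$ has a factor $p^e$ with $p\ne1$ and $e\ge3r$. Outside the first and the last $r$ copies of $p$, the boundaries recur with period $|p|$. Consecutive boundaries are at most $r$ apart. Hence $w_\tau$ contains an $(e-3r)$-th power, and $\sigma=\theta\tau$ satisfies $\exp(\sigma)\le k+3r$.

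Now $\sigma\in\Sol(E)$ is a value of one of the given parametric solutions. Insert the exponents, and delete the word parameters whose value is empty. This gives $\sigma=\nu\pi$, where $\pi$ maps variables to words over constants and word parameters, and $\nu$ is a substitution. The words $\pi(U)$ and $\pi(V)$ agree under every choice of the word parameters in $\Sigma^*$. Taking an encoding like $\theta$ with large $k$ shows that they are equal, so $\pi$ is a solution.

Every power that contributes a nonempty factor to $\pi(U)$ has exponent at most $\exp(\sigma)$. Thus $|\pi|$ is bounded independently of $\tau$. By Lemma~\ref{lem:tight}(1), the solutions $\tau$, $\sigma$, and $\pi$ have equally many anchored gaps. Therefore $|\tau|\le|\pi|$.
\end{proof}

\section{Self-Similar Solutions}\label{sec:self}

We compress a tight solution in phases. If many phases are needed, then a stretch of them can be repeated. The repetition must preserve the connections between cells, since otherwise the resulting solutions might all be images of one short solution.

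\subsection{Contractions}

In this section each equation has its own finite alphabet, which contains its constants and the letters of its solutions. A cell is \emph{explicit} if it is occupied by a constant on one of the two sides. A solution is \emph{rooted} if every cell is connected to an explicit cell. Its \emph{pattern} is the equivalence relation on the occurrences of constants that records which of them occupy connected cells.

Let $F$ be the equation $U=V$ over $\Gamma$, and let $F'$ be $U'=V'$ over $\Gamma'$. A \emph{contraction} from $F$ to $F'$ consists of a nonerasing morphism $h:\Gamma'^*\to\Gamma^*$ and words $\lambda(X)\in\Gamma^*X\Gamma^*\cup\Gamma^*$ such that
\[
\lambda(U)=h(U'),\qquad \lambda(V)=h(V').
\]
Here $\lambda$ fixes constants and $h$ fixes variables. The \emph{expansion} of a solution $\sigma'$ of $F'$ is obtained by replacing $X$ in $\lambda(X)$ by $h(\sigma'(X))$. It is a solution $\sigma$ of $F$ with $w_\sigma=h(w_{\sigma'})$.

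\begin{lemma}\label{lem:pattern}
Fix a contraction, and let $\sigma$ be the expansion of $\sigma'$.
\begin{bracketenumerate}
\item If $\sigma$ is rooted, then $\sigma'$ is rooted.
\item If $\sigma'$ is rooted, then its pattern determines the pattern of $\sigma$, the number of classes of cells of $\sigma$, and whether $\sigma$ is rooted.
\end{bracketenumerate}
\end{lemma}
\begin{proof}
View a cell of $w_\sigma$ as a pair $(c,o)$, where $c$ is a cell of $w_{\sigma'}$ and $o$ is an offset in the image of its letter. There are two kinds of links. Those within the words $h(\sigma'(X))$ join $(c,o)$ to $(c',o)$ for linked cells $c,c'$. Those within the constant parts of the words $\lambda(X)$ join pairs whose first components are explicit. The links of the second kind and the explicit cells of $\sigma$ are specified by the contraction, in terms of offsets and occurrences of constants in $F'$.

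A class of $\sigma'$ without explicit cells thus gives a class of $\sigma$ without explicit cells, which proves (1). If $\sigma'$ is rooted, then the classes under links of the first kind correspond to pairs consisting of a class of the pattern and an offset. This proves (2).
\end{proof}

\subsection{Splitting at Descents}

Let $\tau$ be a tight solution of $E$ and put $s=8n+4$. Set $\lambda(X)=cX$ if $\tau(X)$ begins with the letter $c$, and $\lambda(X)=1$ if $\tau(X)=1$. With $h$ the identity, this is a contraction to an equation $F_0$, and $\tau$ is the expansion of a solution $\sigma_0$. By Lemma~\ref{lem:tight}(3), applied to shortest chains, $\sigma_0$ is rooted.

Suppose that $\sigma_j$ is a rooted solution of an equation $F_j$ with at most $n$ occurrences of variables and at most $s$ occurrences of constants. Its solution word $w_j$ then contains at most $s$ distinct letters. If $|w_j|\le s$, we stop and call $j$ the \emph{depth} of $\tau$. Otherwise we perform the following \emph{phase}.

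Order the letters linearly. A \emph{descent} is a gap whose left letter is strictly greater than its right letter. Choose the order, by any fixed effective rule, so that at most half of the pairs of adjacent constants in $F_j$ form descents. This is possible because an order can be reversed. Split $w_j$ at its descents and introduce a new letter for each distinct piece. This gives $w_{j+1}$ and a morphism $h_j$ with $h_j(w_{j+1})=w_j$.

If $\sigma_j(X)$ has at least two descents, put $\lambda(X)=\ell Xr$, where $\ell$ is its prefix up to the first descent and $r$ is its suffix from the last descent on. Otherwise put $\lambda(X)=\sigma_j(X)$. The maximal constant segments of the resulting sides consist of whole pieces. We obtain a contraction to an equation $F_{j+1}$, with a solution $\sigma_{j+1}$ whose expansion is $\sigma_j$. By Lemma~\ref{lem:pattern} it is rooted.

There are at most $n+2$ constant segments. Inside them, at most $s/2$ descents lie between adjacent old constants, at most $2n$ lie at the ends of old variable occurrences, and at most $n$ lie inside removed variables. So $F_{j+1}$ has at most $s/2+4n+2=s$ occurrences of constants, and the process can continue.

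In a word with at most $s$ distinct letters,
\begin{equation}\label{eq:descents}
\text{any $s$ consecutive interior gaps include one that is not a descent.}
\end{equation}
Hence $|w_{j+1}|\le(1-\frac1{2s})|w_j|$, and the process stops. Each piece is a product of at most $s$ powers of letters. This proves the following.

\begin{lemma}\label{lem:depth}
For fixed $E$, a tight solution $\tau$ has depth $J=O(\log(2+|\tau|))$ and a run-length grammar of size $O(J+1)$.
\end{lemma}

\subsection{Repeating Phases}

The \emph{state} at level $j$ consists of $F_j$, the pattern of $\sigma_j$, and the set of factors of length two of $w_j$, up to a common renaming of letters. The number of states is at most a computable number $M=M(n)$.

\begin{proposition}\label{prop:pump}
Suppose that $E$ has a tight solution of depth greater than $M$. Then there are morphisms $\varphi,\psi$, a word $u$, and solutions $\rho_t$ of $E$ with $w_{\rho_t}=\psi\varphi^t(u)$ such that $\exp(\rho_t)$ is bounded, $|\rho_t|\to\infty$, and each $\rho_t$ has at most $n$ classes of cells. In particular, $E$ has arbitrarily long tight solutions of bounded exponent of periodicity.
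\end{proposition}
\begin{proof}
Choose levels $i<j$ below the depth with equal states, and rename letters so that $F_i=F_j$. Put
\[
u=w_j,\qquad \varphi=h_i\cdots h_{j-1},\qquad \psi=h_0\cdots h_{i-1}.
\]
Expand $\sigma_j$ through the phases $j-1,\dots,i$, and do this $t$ times in all. Then expand through the phases $i-1,\dots,0$ and the initial contraction. Call the result $\rho_t$. By Lemma~\ref{lem:pattern} and induction, each intermediate solution of an equation $F_l$ is rooted and has the pattern of $\sigma_l$. So $\rho_t$ has as many classes of cells as the given tight solution, that is, at most $n$.

For a nonerasing morphism $h$ and $|v|\ge2$, the factors of length two of $v$ determine those of $h(v)$. Each intermediate word at level $l$ therefore has the same factors of length two as $w_l$. In particular, every $\varphi^t(u)$ contains the same letters. Since $|\varphi(u)|>|u|$, the lengths tend to infinity.

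The images of letters under $h_l$ have no descents, and each factor $cd$ of $w_{l+1}$ gives a descent between $h_l(c)$ and $h_l(d)$. Consequently $w_{\rho_t}$ is reduced to $u$ by repeatedly splitting at descents. At each stage there are at most $s$ distinct letters, and the pieces have length at most some $\Lambda$ that does not depend on $t$.

Put $D=2s+1$ and let $e>D+\max(\Lambda+1,|u|)$. Call a word \emph{repetitive} if, for some $d\ge1$, it has a factor $v$ of period $d$ and length $ed-D$. We claim that splitting at descents preserves this property.

We have $|v|>d$ and $|v|>\Lambda$, so $v$ has a descent. Extend $v$ periodically to length $ed+1$. The extension has exactly $ed'$ descents, where $d'\ge1$ is the number of descents per period. Of its interior gaps, the last $D+1=2s+2$ are not interior to $v$. By~\eqref{eq:descents}, at most $D-1$ of these are descents. So at least $ed'-D$ pieces lie between the first and the last descent of $v$. They form a factor of period $d'$ at the next stage, which proves the claim.

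The word $u$ is too short to be repetitive. Hence $\exp(\rho_t)<e$ for all $t$. Finally write $\rho_t=\theta_t\tau_t$ with $\tau_t$ tight. Then $\exp(\tau_t)<e$, and $|\tau_t|\ge|\rho_t|/n$ by Lemma~\ref{lem:tight}(4).
\end{proof}

\section{Equations with a Power Predicate}\label{sec:star}

We call a formula \emph{existential} if it is an existentially quantified Boolean combination of word equations and conditions $x\in y^*$, interpreted in $\Sigma^*$. This section proves that satisfiability of such formulas is decidable.

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Negations can be removed. Two words differ if one is a proper prefix of the other, or if they have a common prefix followed by distinct letters. The condition that $y$ is not a prefix of $v$ is expressed in the same way. Moreover, $x\notin y^*$ holds if and only if $y=1\neq x$, or $x=uv$ where $u\in y^*$, $v\neq1$, and $y$ is not a prefix of $v$.

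It thus suffices to treat a conjunction of $N$ conditions of the forms $Z=XY$, $X=c$ with $c\in\Sigma\cup\{1\}$, and $X\in Y^*$. If there is no condition of the last form, use Makanin's theorem. Otherwise we compute a number $\kappa$ with the following property: if the conjunction has a solution, then it has one in which $X=Y^e$ with $e\le\kappa$ for one of the conditions $X\in Y^*$. Trying all these possibilities removes one such condition, and the theorem follows by induction on their number.

Let $\sigma$ be a solution. If $\sigma(X)=1$ for some condition $X\in Y^*$, take $e=0$. Otherwise let $q$ be a longest primitive root of a word $\sigma(Y)$, taken over all conditions $X\in Y^*$.

Call an occurrence of $q$ \emph{inner} if it is immediately preceded and followed by $q$. Distinct inner occurrences are disjoint, because $q$ is primitive. A \emph{stretch} is a maximal sequence of consecutive inner occurrences. Introduce an unknown positive integer for each stretch of each word $\sigma(X)$. An assignment to the unknowns changes $\sigma$ by replacing each stretch with the corresponding power of $q$.

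Consider a condition $Z=XY$. The inner occurrences in $\sigma(Z)$ are those of $\sigma(X)$, those of $\sigma(Y)$, and at most three new ones, whose surrounding $q^3$ crosses the junction. A stretch of $\sigma(Z)$ without a new occurrence is a single old stretch. This gives an equation that identifies two unknowns. Each of the at most three other stretches consists of at most three new occurrences and at most four old stretches, which gives a linear equation. Every assignment satisfying these equations preserves $Z=XY$. The conditions $X=c$ involve no stretches.

Now consider a condition $X\in Y^*$, with $\sigma(X)=p^i$ and $\sigma(Y)=p^j$ for a primitive word $p$. If $p$ is not conjugate to $q$, then neither word has a stretch, by Lemma~\ref{lem:fw}, and both remain unchanged. If $p$ is conjugate to $q$, then $p^i$ either has no stretch and $i\le3$, or it has exactly one, of exponent $i-2$ or $i-3$. Changing that exponent changes $i$ by the same amount. So $i$ and $j$ are constants or unknowns plus constants, and the condition becomes $j\mid i$.

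Carry out the identifications. Unknowns that occur in no remaining condition keep their old values. What is left is a solvable system of linear equations and divisibilities whose size is bounded by a computable function of $N$. There are finitely many such systems. By the theorem of Bel'tyukov and Lipshitz we can determine the solvable ones and find a solution of each in positive integers. Let $\kappa$ exceed all numbers in these solutions by three. Using the chosen solution for our system gives $X=Y^{i/j}$ with $i/j\le\kappa$ in a condition with root $q$.
\end{proof}

\section{Decoding Tight Solutions}

We now pass from small grammars to parametrizations, in a form that can be verified by Theorem~\ref{thm:star}.

\subsection{Terms and Decoders}

A \emph{term} is built from $1$, constants, and variables by the following partial operations on words:
\begin{itemize}
\item the product $xy$;
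\item the quotients $x^{-1}y$ and $yx^{-1}$, defined if $x$ is a prefix, respectively a suffix, of $y$;
\item the remainder $\rem(y,x)=r$, defined if $y\in x^*r$ for a proper prefix $r$ of $x$;
\item the word $\gcd(x,y)$, defined if $x$ and $y$ are nonempty and commute, which is their common prefix of length $\gcd(|x|,|y|)$.
\end{itemize}
Taking primitive roots or longest common prefixes is deliberately not allowed, since it would destroy the first of the following properties.

\begin{lemma}\label{lem:terms}
Let $t$ be a term.
\begin{bracketenumerate}
\item If $t$ has the value $v$ at $\tau$, then it has the value $\theta(v)$ at $\theta\tau$ for every substitution $\theta$.
\item Over $\Sigma$, both ``$t$ has the value $z$'' and ``$t$ is undefined'' are existential.
\end{bracketenumerate}
\end{lemma}
\begin{proof}
It suffices to check single operations, for which (1) is immediate. The graphs of the product, the quotients, and the remainder are existential by definition. We have $z=\gcd(x,y)$ if and only if $x,y\in z^*\setminus\{1\}$ and $u=zv$ for some $u\in x^*$ and $v\in y^*$. A quotient is undefined if a prefix or suffix condition fails. The remainder $\rem(y,x)$ is undefined if and only if $x=1$ or $y$ is not a prefix of $xy$. Finally, $\gcd(x,y)$ is undefined if and only if $x=1$, $y=1$, or $xy\ne yx$.
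\end{proof}

\begin{definition}
A \emph{scheme} is a finite list of variables that includes $\cX$. Each variable $Y$ in the list is \emph{free}, or has a \emph{product rule} $Y=v$ with $v$ a word in constants and earlier variables, or has a \emph{power rule} $Y\in P^*$ with an earlier variable $P$ as its \emph{base}. A scheme may also contain \emph{balance equations}
\[
P^cY_1\cdots Y_k=P^{c'}Y'_1\cdots Y'_l ,
\]
where $c,c'\in\N$ and all $Y_i,Y_i'$ have base $P$. These induce linear equations on the exponents in the power rules, which we require to be simultaneously solvable in $\N$.

A \emph{model} is an assignment of words satisfying all rules and balance equations. The scheme is \emph{sound} if each model over $\Sigma$ restricts to a solution of $E$.
\end{definition}

The restrictions of the models of a sound scheme are the values of a parametric solution. Indeed, take the free variables as word parameters and one numerical parameter for each power rule. If a base is nonempty in a model, then its exponents satisfy the linear equations. If it is empty, then its exponents are irrelevant and can be chosen to satisfy them.

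\begin{definition}
A \emph{decoder} is a scheme together with a term over $\cX$ for each of its variables, the term for $X\in\cX$ being $X$. It \emph{accepts} $\sigma$ if all terms are defined at $\sigma$ and their values form a model.
\end{definition}

By Lemma~\ref{lem:terms}(1), a decoder that accepts $\tau$ also accepts every $\theta\tau$. The rest of this section proves the following statement.

\begin{proposition}\label{prop:decode}
Let $\tau_1,\tau_2,\dots$ be tight solutions of $E$ with run-length grammars of bounded size. Then some sound decoder accepts $\tau_m$ for infinitely many $m$.
\end{proposition}

\subsection{Bounded Products of Powers}

Fix a nonprincipal ultrafilter on the indices. From now on, words, gaps, and numbers depend on $m$. We suppress $m$, and each assertion is meant for almost all $m$ with respect to the ultrafilter. A number is \emph{bounded} if it is at most some constant. Otherwise it exceeds every constant. Data from a fixed finite set may be treated as independent of $m$.

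Write $w=w_\tau$. A word is \emph{definable} if it is the value at $\tau$ of a term that does not depend on $m$. A gap $x$ is definable if $w[0,x]$ is. Cuts are definable, and so is the factor between two definable gaps. A gap linked to a definable gap is definable, by one quotient and one product.

For a finite set $Q$ of primitive words, let $\gen Q$ consist of the products of boundedly many letters and powers of members of $Q$. Call $Q$ a \emph{basis} if each $q\in Q$ is such a product using only members strictly shorter than $q$.

\begin{lemma}\label{lem:basis}
If $Q$ is a basis, then $\gen Q$ is closed under factors. Every word with a run-length grammar of bounded size lies in $\gen Q$ for some basis $Q$.
\end{lemma}
\begin{proof}
A factor of $q^e$ is a product of a power of $q$ and at most two factors of $q$. The first claim follows by induction along the members of $Q$, ordered by length.

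For the second claim, go through the entries of the grammar. Only a power of a nonempty word $v\in\gen Q$ needs attention. The primitive root $q$ of $v$ is a factor of $v$ and lies in $\gen Q$. Either $q\in Q$, or its representation uses only shorter members. In both cases $Q\cup\{q\}$ is a basis.
\end{proof}

We prove by induction on $|Q|$, for all equations at once, that a tight solution $\tau$ with $w\in\gen Q$ is accepted by a sound decoder. This implies Proposition~\ref{prop:decode}.

If $Q=\emptyset$, then $w$ has bounded length, and $\tau$ is independent of $m$ up to renaming letters. Every gap is joined to a cut by boundedly many links, so every letter of $w$ is definable. Take a free variable for each letter outside $\Sigma$, and the product rules $X=\tau(X)$. This gives a sound decoder that accepts $\tau$.

\subsection{Long Runs}

Now let $p$ be a longest member of $Q$, and put $Q'=Q\setminus\{p\}$. Then $Q'$ is a basis and $p\in\gen{Q'}$. A length is \emph{small} if it is at most a constant times $|p|$, and \emph{large} otherwise. Two gaps are \emph{near} each other if their distance is small.

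A \emph{run} of a word is a maximal interval of at least $2|p|$ cells whose label is a factor of $p^\omega$. Distinct runs share fewer than $|p|$ cells. A run is \emph{long} if its length is large.

\begin{lemma}\label{lem:runs}
The word $w$ has boundedly many long runs, and the lengths of all its other runs have a common small bound. The same holds for each $\tau(X)$. A factor of $w$ that has small intersection with each long run lies in $\gen{Q'}$.
\end{lemma}
\begin{proof}
Write $w$ as a product of $K$ letters and powers of members of $Q$, with $K$ constant. A run of length at least $2K|p|$ shares at least $2|p|$ cells with one of these factors. By Lemma~\ref{lem:fw}, the factor is a power of a conjugate of $p$, so it lies inside that run and inside no other. Hence there are at most $K$ such runs.

The runs of $\tau(X)$ are intersections of runs of $w$ with an occurrence of $X$, which gives the second claim. For the last claim, the factor lies in $\gen Q$, and any power of $p$ in its representation has bounded exponent.
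\end{proof}

If $w$ has no long run, then $w\in\gen{Q'}$ and we are done. So assume that long runs exist. The next two lemmas are the places where tightness is used to define gaps.

\begin{lemma}\label{lem:ends}
Every long run of $w$ contains a definable gap near each of its ends. The same holds for every long run of a word $\tau(X)$, within each occurrence of $X$.
\end{lemma}
\begin{proof}
Call the left end $x$ of a long run \emph{bad} if the run contains no definable gap near $x$. Then $x$ is not a cut, and the next cut to its right is at a large distance. So every variable occurrence containing $x$ contains the cell before $x$ and a large number of cells after it.

It follows that every gap linked to $x$ is again the left end of a long run. It is bad as well, since a definable gap near it in that run could be carried back along the link. The set of bad left ends is thus closed under links and contains no cut. By tightness it is empty. Right ends are symmetric.

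In an occurrence of $X$, each end of a long run of $\tau(X)$ is a cut or an end of the surrounding long run of $w$. This gives the second claim.
\end{proof}

For each long run of each $\tau(X)$, fix two such gaps, at the same offsets in all occurrences of $X$. We call them the \emph{chosen gaps} of the surrounding long runs of $w$. Since there are boundedly many cuts, every long run of $w$ has chosen gaps.

\begin{lemma}\label{lem:marks}
Each long run $R$ of $w$ can be given a definable word $P_R$ of small positive length, and a set of gaps called its \emph{marks}, with the following properties.
\begin{bracketenumerate}
\item The marks are the gaps of $R$ in one residue class modulo $|P_R|$, and the factor between consecutive marks is $P_R$.
\item Suppose that a long run of $\tau(X)$ lies in $R$ in one occurrence of $X$ and in $R'$ in another. Then $P_R=P_{R'}$, and on this run the links match the marks of $R$ with those of $R'$.
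\item Every mark of $R$ near a chosen gap of $R$ is definable.
\end{bracketenumerate}
\end{lemma}
\begin{proof}
Form a graph whose vertices are the long runs of $w$, with an edge from $R$ to $R'$ for each instance of the situation in (2). It has bounded size. We treat one connected component $\cC$ at a time.

Identify the gaps of the two-sided infinite word $\cdots ppp\cdots$ with $\Z$. Give the gaps of each run in $\cC$ integer coordinates by placing its label in this word. The placement can be changed by any multiple of $|p|$. Since $p$ is primitive, the links along an edge translate coordinates by a multiple of $|p|$. Choose the placements so that the translations along a spanning tree of $\cC$ are zero.

For integers $i,j$, write $i\approx j$ if the factor of the infinite word between $i$ and $j$ is definable. This is an equivalence relation, because products and quotients are available. It is invariant under translation by multiples of $|p|$. The coordinates of the chosen gaps in one run are equivalent. An edge of the spanning tree links two chosen gaps with the same coordinate. So the coordinates of all chosen gaps in $\cC$ are equivalent. Let $o$ be the least of them.

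An edge with translation $d$ links chosen gaps with coordinates $i$ and $i+d$. Hence $o\approx i+d\approx o+d$, and the factor from $o$ to $o+|d|$ is definable. These factors are powers of one conjugate of $p$. Let $g\ge0$ be the greatest common divisor of all translations in $\cC$. If $g\ne0$, then the factor $P$ from $o$ to $o+g$ is definable by means of the operation $\gcd$.

We claim that $g$ is nonzero and small. Suppose otherwise. Call a coordinate \emph{special} if it belongs to an end of a run in $\cC$ or to a cut in such a run. There are boundedly many special coordinates. Since a run is long and $g$ is zero or large, some gap of a run in $\cC$ has a coordinate $i$ at a large distance $H$ from all integers that are congruent to a special coordinate modulo $g$. (Congruence modulo zero is equality.)

Let $\Omega$ be the set of gaps of runs in $\cC$ whose coordinate is congruent to $i$ modulo $g$. Each of them is at distance at least $H$ from the ends of its run and from all cuts. So, in every occurrence of a variable $X$ containing it, it lies in a long run of $\tau(X)$. All its links therefore follow edges of $\cC$ and lead to $\Omega$. Thus $\Omega$ is nonempty, closed under links, and free of cuts. This contradicts tightness and proves the claim.

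For $R$ in $\cC$, put $P_R=P$ and mark the gaps with coordinate congruent to $o$ modulo $g$. Then (1) and (2) hold. Let $x$ be a chosen gap of $R$ with coordinate $i\ge o$. The factor from $o$ to $i$ is definable, and so is its remainder $r$ modulo $P$. A mark near $x$ is $x-|r|+jg$ for an integer $j$ of bounded absolute value. The prefix of $w$ up to this mark is $w[0,x]\,(r^{-1}P^j)$ if $j\ge1$, and $w[0,x]\,(P^{|j|}r)^{-1}$ otherwise. This proves (3).
\end{proof}

\subsection{Removing the Long Runs}

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
It remains to complete the induction step. In each long run of each $\tau(X)$, select two marks that are near its two ends but at distance at least $|p|$ from them. Call the interval between these marks a \emph{block}. By Lemma~\ref{lem:marks}, its ends are definable marks in every occurrence of $X$. Different blocks of $\tau(X)$ are disjoint. We obtain
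\begin{equation}\label{eq:blocks}
\tau(X)=x_0P_1^{e_1}x_1\cdots P_k^{e_k}x_k ,
\end{equation}
where $k$ is bounded, $e_i\ge1$, and each $P_i$ is one of the words $P_R$. All words $x_i$, $P_i$, and $P_i^{e_i}$ are definable. The words $x_i$ and $P_i$ lie in $\gen{Q'}$ by Lemma~\ref{lem:runs}.

Let $R_1,\dots,R_l$ be the long runs of $w$ from left to right. Each contains blocks from both sides of the equation. Let $I_j$ be the smallest interval containing all blocks in $R_j$. The intervals $I_j$ are disjoint, and their ends are definable marks. Thus
\begin{equation}\label{eq:hulls}
w=z_0P_{R_1}^{f_1}z_1\cdots P_{R_l}^{f_l}z_l
\end{equation}
with definable words $z_j$. The blocks from either side cover all of $R_j$ except a small number of cells. In particular, $z_j\in\gen{Q'}$.

Introduce a new variable for each word $x_i$ in~\eqref{eq:blocks}, for each distinct word $P_R$, and for each $z_j$. Let $\tau'$ assign these words to the new variables, which we denote by the same symbols. Substituting~\eqref{eq:blocks} turns $U$ into an alternating product of blocks and words $v$ in constants and variables $x_i$. Each such $v$ satisfies an equation
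\[
v=P_{R_j}^{\,c}\qquad\text{or}\qquad v=P_{R_j}^{\,c}\,z_j\,P_{R_{j+1}}^{\,c'} .
\]
The first form applies if both neighboring blocks lie in $R_j$. The second applies if they lie in $R_j$ and $R_{j+1}$, with the first or last power omitted at the ends of $U$. The exponents $c,c'$ are bounded, so we may treat them as fixed. Let $E'$ consist of these equations and the corresponding ones for $V$. Then $\tau'$ solves $E'$, and $w_{\tau'}\in\gen{Q'}$.

Each $f_j$ is a constant plus the sum of the exponents of the blocks of $U$ in $R_j$, and likewise for $V$. Equating the two expressions gives one linear equation for each $j$. We have the following property.
\begin{itemize}
\item[$(*)$] For every solution of $E'$ and all exponents satisfying these linear equations, the right-hand sides of~\eqref{eq:blocks} define a solution of $E$.
\end{itemize}
Indeed, the equations of $E'$ rewrite both $U$ and $V$ to the form~\eqref{eq:hulls}, with the same exponents.

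We check that $\tau'$ is tight. Otherwise $\tau'=\theta\tau''$ for a solution $\tau''$ of $E'$ that uses a letter $d$ with $|\theta(d)|\ge2$. This letter occurs in the value of some $x_i$ or $P_R$, because each $z_j$ is a factor of one of the words $v$. Applying $(*)$ to $\tau''$ with the original exponents gives a solution $\tilde\tau$ of $E$ that uses $d$ and satisfies $\theta\tilde\tau=\tau$. This is impossible, since $\tau$ is tight.

By induction, a sound decoder for $E'$ accepts $\tau'$. In its terms, replace each variable of $E'$ by a term defining its value from $\tau$. For each block in~\eqref{eq:blocks}, append a variable with the power rule for its base and with a term defining the block. Then append the variables of $E$, with the product rules~\eqref{eq:blocks}. Finally, add the above linear equations as balance equations. They are solvable, as the original exponents show. The new scheme is sound by $(*)$, and the new decoder accepts $\tau$.
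\end{proof}

\begin{corollary}\label{cor:cover}
If the tight solutions of $E$ have run-length grammars of bounded size, then there are finitely many sound decoders such that each solution of $E$ is accepted by one of them. In particular, $E$ is parametrizable.
\end{corollary}
\begin{proof}
Enumerate the sound decoders. If no finite set suffices, then for each $m$ some solution $\theta_m\tau_m$, with $\tau_m$ tight, is rejected by the first $m$ of them. They also reject $\tau_m$. This contradicts Proposition~\ref{prop:decode}.
\end{proof}

\section{The Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
The implication $(1)\Rightarrow(2)$ is Proposition~\ref{prop:easy}. If (2) holds, then all tight solutions have depth at most $M$ by Proposition~\ref{prop:pump}, and (3) follows from Lemma~\ref{lem:depth}. The implication $(3)\Rightarrow(1)$ is Corollary~\ref{cor:cover}. If (3) fails, then some tight solution has depth greater than $M$, and Proposition~\ref{prop:pump} gives the final assertion.
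\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Run two searches in parallel. The first enumerates the solutions over $\Sigma$ and $n$ further letters, looking for a tight one of depth greater than $M$. By the preceding proof, it succeeds if and only if $E$ is not parametrizable.

The second enumerates finite sets of decoders. It tests whether all their schemes are sound and whether every $\sigma\in\Sol(E)$ is accepted by one of them. The existence of a model violating $U=V$ is an existential statement. By Lemma~\ref{lem:terms}(2), so is the existence of a solution rejected by all the decoders: for each decoder, either some term is undefined, or all terms have values and these violate a rule or balance equation. Both tests are therefore decidable by Theorem~\ref{thm:star}. By Theorem~\ref{thm:char} and Corollary~\ref{cor:cover}, this search succeeds if and only if $E$ is parametrizable. The schemes that it finds form a parametrization.
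\end{proof}

\subsection{Consequences}

The two cases of Theorem~\ref{thm:char} are separated by a gap in compressibility.

\begin{corollary}
Let $\gamma_E(N)$ be the least number such that every tight solution of length at most $N$ has a run-length grammar of at most that size. If $E$ is parametrizable, then $\gamma_E$ is bounded. Otherwise $\gamma_E(N)=\Theta(\log N)$.
\end{corollary}
\begin{proof}
The upper bounds follow from Theorem~\ref{thm:char} and Lemma~\ref{lem:depth}. In Proposition~\ref{prop:pump} the ratios $|\rho_{t+1}|/|\rho_t|$ are bounded. So for all large $N$ there is a tight solution of length between $cN$ and $N$ with exponent of periodicity at most $k$, for constants $c>0$ and $k\ge2$. In a smallest grammar for it, every entry is a nonempty factor. Each new entry thus multiplies the maximal length by at most $k$.
\end{proof}

Now suppose that each variable is required to lie in a given regular language, and that the lengths of the variables must satisfy a given formula of Presburger arithmetic.

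\begin{corollary}\label{cor:length}
Satisfiability with regular constraints and Presburger length constraints is decidable for parametrizable systems of word equations.
\end{corollary}
\begin{proof}
Compute finitely many sound schemes that cover $\Sol(E)$, and consider each in turn. Let $\mu$ be a morphism to a finite monoid that recognizes the regular constraints. Try all values $\mu(Y)$, for the variables $Y$ of the scheme, that respect the constraints and the product rules.

The possible lengths of a free variable form an effectively ultimately periodic set. Product rules and balance equations give linear equations on lengths. For a power rule $Y\in P^*$, the exponents $e$ with $\mu(P)^e=\mu(Y)$ form a finite union of progressions $c+d\N$. Each progression gives the condition that $|Y|=c|P|+z$ for a multiple $z$ of $d|P|$.

Conversely, lengths satisfying these conditions come from a model with the prescribed values of $\mu$: choose words for the free variables and evaluate the rules. After eliminating quantifiers from the length constraint, we are left with an existential formula over $(\N,0,1,+,\mid)$. Its satisfiability is decidable.
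\end{proof}

\section{Conclusion and Open Problems}

Every system of word equations falls into one of two classes, and the class can be determined by an algorithm. Either finitely many formulas with exponents give all solutions, or iterating a morphism produces solutions of bounded exponent of periodicity that are not images of boundedly short ones. The Fibonacci solutions of $XabY=YbaX$ are thus an instance of the only phenomenon that can prevent a parametrization. We close with three questions that our proofs leave open.

Our procedure ends in an exhaustive search, and Proposition~\ref{prop:decode} was proved by compactness.

\begin{problem}
What is the complexity of deciding parametrizability, and how large must a parametrization be?
\end{problem}

Theorem~\ref{thm:char} provides a single morphism, whereas the solutions of $XabY=YbaX$ are generated by a free choice between two.

\begin{problem}
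Does every non-parametrizable equation have a family of tight solutions generated by the Sturmian morphisms?
\end{problem}

Regular constraints can remove all solutions of bounded exponent but finitely many, even when the equation itself is not parametrizable.

\begin{problem}
Do Theorems~\ref{thm:char} and~\ref{thm:dec} extend to equations with regular constraints, if word parameters may range over regular languages?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AHT}
I.~Agol, J.~Hass, and W.~Thurston.
The computational complexity of knot genus and spanning area.
\emph{Trans. Amer. Math. Soc.}, 358:3821--3850, 2006.

\bibitem{Beltyukov}
A.~P. Bel'tyukov.
Decidability of the universal theory of natural numbers with addition and divisibility.
\emph{Zap. Nauchn. Sem. LOMI}, 60:15--28, 1976.

\bibitem{Czeizler}
E.~Czeizler.
The non-parametrizability of the word equation $xyz=zvx$: A short proof.
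\emph{Theoret. Comput. Sci.}, 345:296--303, 2005.

\bibitem{DK}
J.~D. Day and M.~Konefal.
Word equations with length constraints via weak arithmetics and matrix reachability problems.
In \emph{Reachability Problems}, 2025.

\bibitem{DJP}
V.~Diekert, A.~Je\.z, and W.~Plandowski.
Finding all solutions of equations in free groups and monoids with involution.
\emph{Inform. and Comput.}, 251:263--286, 2016.

\bibitem{DNT1}
V.~Diekert, S.~Natterer, and A.~Thumm.
Quadratic word equations with regular constraints and the exponent of periodicity.
arXiv:2511.08208, 2025.

\bibitem{DNT2}
V.~Diekert, S.~Natterer, and A.~Thumm.
Quadratic equations in graph products of groups and the exponent of periodicity.
\emph{J. Groups Complex. Cryptol.}, 18(1), 2026. arXiv:2602.22123.

\bibitem{Gambhir}
S.~Gambhir.
Satisfiability of word equations with length constraints is undecidable.
arXiv:2612.13897, 2026.

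\bibitem{Hme}
Ju.~I. Hmelevski\u{\i}.
Equations in free semigroups.
\emph{Proc. Steklov Inst. Math.}, 107, 1971. English translation, Amer. Math. Soc., 1976.

\bibitem{Jaffar}
J.~Jaffar.
Minimal and complete word unification.
\emph{J. ACM}, 37:47--85, 1990.

\bibitem{Jez}
A.~Je\.z.
Recompression: A simple and powerful technique for word equations.
\emph{J. ACM}, 63(1), 2016.

\bibitem{KMP}
J.~Karhum\"aki, F.~Mignosi, and W.~Plandowski.
The expressibility of languages and relations by word equations.
\emph{J. ACM}, 47:483--505, 2000.

\bibitem{KS}
J.~Karhum\"aki and A.~Saarela.
An analysis and a reproof of Hmelevskii's theorem.
In \emph{DLT 2008}, LNCS 5257, pages 467--478.

\bibitem{KP}
A.~Ko\'scielski and L.~Pacholski.
Complexity of Makanin's algorithm.
\emph{J. ACM}, 43:670--684, 1996.

\bibitem{Lentin}
A.~Lentin.
\emph{\'Equations dans les mono\"{\i}des libres}.
Gauthier-Villars, 1972.

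\bibitem{LM}
A.~W. Lin and R.~Majumdar.
Quadratic word equations with length constraints, counter systems, and Presburger arithmetic with divisibility.
\emph{Log. Methods Comput. Sci.}, 17(4), 2021.

\bibitem{Lipshitz}
L.~Lipshitz.
The Diophantine problem for addition and divisibility.
\emph{Trans. Amer. Math. Soc.}, 235:271--283, 1978.

\bibitem{Lothaire}
M.~Lothaire.
\emph{Combinatorics on Words}.
Addison-Wesley, 1983.

\bibitem{Lyndon}
R.~C. Lyndon.
Equations in free groups.
\emph{Trans. Amer. Math. Soc.}, 96:445--457, 1960.

\bibitem{Makanin}
G.~S. Makanin.
The problem of solvability of equations in a free semigroup.
\emph{Mat. Sbornik}, 103(145):147--236, 1977.

\bibitem{Plandowski}
W.~Plandowski.
An efficient algorithm for solving word equations.
In \emph{STOC 2006}, pages 467--476.

\bibitem{PR}
W.~Plandowski and W.~Rytter.
Application of Lempel--Ziv encodings to the solution of word equations.
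In \emph{ICALP 1998}, LNCS 1443, pages 731--742.

\bibitem{Saarela}
A.~Saarela.
An improved version of Hmelevskii's theorem on three-variable word equations.
In \emph{STACS 2026}, LIPIcs 364, article 77.

\bibitem{Sela}
Z.~Sela.
Word equations: Pairs and their Makanin--Razborov diagrams.
arXiv:1607.05431.

\bibitem{Weinbaum}
C.~M. Weinbaum.
Word equation $ABC=CDA$, $B\neq D$.
\emph{Pacific J. Math.}, 213:157--162, 2004.

\end{thebibliography}
\end{document}
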